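# Dual convolution for affine groups and the exact range of weak amenability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choi and Ghandehari found an explicit "dual convolution" of nuclear operators on $L^p(\mathbb R^\times)$, which for $p=2$ models the Fourier algebra of $\mathbb R\rtimes\mathbb R^\times$. We extend their theorem to second countable groups $V\rtimes H$, with $V$ abelian, that have a free conull dual orbit, and show that this orbit hypothesis is necessary. We answer their four questions about the case $p\ne2$. In particular, their algebra is weakly amenable exactly when $p\neq2$. More generally, we attach to every locally compact group $G$ a number $\kappa(G)$, computed from Kirillov forms, and prove that the Figà-Talamanca–Herz algebra $\mathrm A_p(G)$ is weakly amenable if and only if $\max(p,p')>\kappa(G)$. The same threshold governs dual convolution for $\mathbb R^n\rtimes H$.

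## 1. Introduction

### 1.1 Background and motivation

As a Banach space, the Fourier algebra of $\mathbb R\rtimes\mathbb R^\times$ is the trace class on $L^2(\mathbb R^\times)$. Eymard and Terp [ET] asked what pointwise multiplication becomes under this identification. Choi and Ghandehari [CG3] answered with an explicit product $\boxtimes$, called dual convolution. Their formula also makes $L^p(\mathbb R^\times)\widehat\otimes L^{p'}(\mathbb R^\times)$ into a Banach algebra $\mathcal A_p$. They realized $\mathcal A_p$ as an algebra of functions on the group, which for $p\neq 2$ differs from the Figà-Talamanca–Herz algebra. For such $p$ they left open whether it

- (Q1) has a bounded approximate identity;
- (Q2) is weakly amenable;
- (Q3) has no characters other than point evaluations;
- (Q4) is regular and Tauberian, or even contains a nonzero function of compact support.

A commutative Banach algebra is *weakly amenable* if it has no nonzero bounded derivation into its dual. The Fourier algebra $\mathrm A(G)$ has this property exactly when the identity component $G_e$ is abelian. Sufficiency is due to Forrest and Runde [FR]. Necessity, after work of Johnson [Jo] and of Choi and Ghandehari [CG1, CG2] among others, was proved for Lie groups by Lee, Ludwig, Samei and Spronk [LLSS], and in general by Losert [Lo]. Samei [Sa] proved sufficiency for all the algebras $\mathrm A_p(G)$. We know of no earlier result deciding the question for $p\neq2$ and a nonabelian connected group. It turns out that the answer depends on $p$.

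### 1.2 Outline of the paper

Throughout, $1<p<\infty$, $p'$ is the conjugate index, and
$$q=\max(p,p').$$
Section 2 collects background material.

In Section 3 we construct dual convolution on $L^p(H)\widehat\otimes L^{p'}(H)$ for groups $V\rtimes H$ with a free conull dual orbit (Theorem 3.4). We then answer Q1, Q3 and Q4 positively, by a result that needs no hypothesis on orbits (Theorem 3.5).

Sections 4 and 5 concern derivations. Let $\mathfrak g$ be a finite-dimensional real Lie algebra with an inner product. For $\ell\in\mathfrak g^*$ define the skew operator $B_\ell$ by $\langle B_\ell Y,Z\rangle=\ell([Y,Z])$, and put
$$\nu(\ell)=\det(I+B_\ell^*B_\ell)^{1/4},\qquad
\mathfrak g_q=\Big\{X\in\mathfrak g:\ \sup_{\ell\in\mathfrak g^*}\frac{|\ell(X)|}{\nu(\ell)^{2/q}}<\infty\Big\}.\tag{1.1}$$
We prove that differentiation along $X$, after a cutoff, gives a bounded derivation $\mathrm A_p(G)\to\mathrm A_p(G)^*$ precisely when $X\in\mathfrak g_q$.

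Section 6 draws the conclusions. Let $\kappa(\mathfrak g)=\sup\{q\ge2:\mathfrak g_q\neq0\}$, with $\kappa(\mathfrak g)=0$ for abelian $\mathfrak g$. For a locally compact group $G$, let $\kappa(G)$ be the supremum of $\kappa(\operatorname{Lie}S)$ over connected Lie groups $S$ admitting a continuous homomorphism to $G$ with discrete kernel. Theorem 6.5 states that
$$\mathrm A_p(G)\text{ is weakly amenable}\iff \max(p,p')>\kappa(G).$$
Theorem 6.2 gives the same criterion for dual convolution on $\mathbb R^n\rtimes H$. For example, $\kappa$ equals $2$ for $\mathbb R\rtimes\mathbb R^\times$, which answers Q2. It equals $4$ for $\mathbb C\rtimes\mathbb C^\times$, and $2n-2$ for $\mathrm{SU}(n)$. Section 7 contains closing remarks.

## 2. Preliminaries

### 2.1 Notation and general background

All Haar measures are **right** invariant. We write
$$\rho(x)f(y)=f(yx),\qquad f_x(y)=f(xy),\qquad (f\star g)(x)=\int_G f(yx)g(y)\,dy .$$
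The space $\mathrm A_p(G)$ is the image of $L^p(G)\widehat\otimes L^{p'}(G)$ under $\star$, with the quotient norm, and $\mathrm A(G)=\mathrm A_2(G)$. We use the following standard facts [He1, He2, De].

- $\mathrm A_p(G)$ is a regular Banach function algebra in which compactly supported functions are dense. Translations act on it isometrically and strongly continuously.
- Restriction to a closed subgroup $S$ maps $\mathrm A_p(G)$ onto $\mathrm A_p(S)$. For compact normal $N$, the $N$-invariant functions form a copy of $\mathrm A_p(G/N)$.
- $\mathrm A_p(G)$ has a bounded approximate identity if and only if $G$ is amenable.
- For abelian $G$, the inclusion $\mathrm A(G)\subseteq\mathrm A_p(G)$ is contractive, and points are sets of synthesis for $\mathrm A(G)$.

Fubini's theorem and Hölder's inequality give Herz's product formula:
$$(\alpha\star\beta)(f\star g)=\int_G(\alpha f_z)\star(\beta g_z)\,dz,\qquad
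\int_G\|\alpha f_z\|_p\|\beta g_z\|_{p'}\,dz\le\|\alpha\|_p\|\beta\|_{p'}\|f\|_p\|g\|_{p'}.$$
Choosing $\alpha,\beta\in C_c(G)$ with $\alpha\star\beta=1$ on a given compact set, we obtain a localization principle.

**(L)** For each compact $K$ there is a compact $K'$ such that every $u\in\mathrm A_p(G)$ supported in $K$ can be written as $\sum f_n\star g_n$, with $f_n,g_n$ supported in $K'$ and $\sum\|f_n\|_p\|g_n\|_{p'}\le C_K\|u\|$. If $K$ is close enough to $e$, then $K'$ can be taken inside a prescribed neighbourhood of $e$.

### 2.2 Derivations are local

We regard a bounded derivation from a commutative Banach algebra to its dual as a bounded bilinear form satisfying
$$\Phi(u_1u_2,v)=\Phi(u_1,u_2v)+\Phi(u_2,u_1v).\tag{2.1}$$
In a regular function algebra, if $v$ has compact support, then $\Phi(u,v)$ depends only on the values of $u$ near $\operatorname{supp}v$. Indeed, if $u$ vanishes there, choose $w$ with $wv=v$ and $wu=0$, and expand $\Phi(uw,v)=0$.

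**Lemma 2.1.** *If $G_1,G_2$ are locally isomorphic and $\mathrm A_p(G_1)$ is not weakly amenable, then neither is $\mathrm A_p(G_2)$.*

*Proof.* Identify neighbourhoods of $e$, together with their Haar measures. By (L), the two algebras contain the same functions supported in a small neighbourhood $W$, with equivalent norms. Let $\Phi\ne0$ be a derivation on $\mathrm A_p(G_1)$. Using a partition of unity and a translation, we may assume $\Phi(\cdot,v_0)\neq0$ for some $v_0$ with compact support inside $W$. Take cutoffs $\chi_0,\chi_1$ supported in $W$, with $\chi_0v_0=v_0$ and $\chi_1=1$ near $\operatorname{supp}\chi_0$. Then $(u,v)\mapsto\Phi(\chi_1u,\chi_0v)$ is a nonzero derivation on $\mathrm A_p(G_2)$. ∎

## 3. Fusion and dual convolution

**Notation.** Let $V,H$ be second countable locally compact groups, with $V$ abelian and $H$ acting continuously on $V$. Let $G=V\rtimes H$, with product $(b,a)(b',a')=(b+ab',aa')$. We write $\widehat V$ additively, and set $(\omega h)(b)=\omega(hb)$ and $\phi_h(b)=\phi(hb)$. Let $\mathcal N_p=L^p(H)\widehat\otimes L^{p'}(H)$, the space of nuclear operators on $L^p(H)$.

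### 3.1 A fusion formula for semidirect products

Each $\omega\in\widehat V$ induces a representation $\pi_\omega(b,a)\xi(h)=\omega(hb)\xi(ha)$ on $L^p(H)$. Let $\Psi_\omega:\mathcal N_p\to C_b(G)$ be its coefficient map. Define
$$\Theta F=\int_{\widehat V}\Psi_\omega F(\omega)\,d\omega\qquad\text{for }F\in L^1(\widehat V;\mathcal N_p)=\mathrm A(V)\widehat\otimes\mathcal N_p .$$
On elementary tensors,
$$\Theta(\phi,\xi,\eta)(b,a)=\int_H\phi(hb)\,\xi(ha)\,\eta(h)\,dh.\tag{3.1}$$
Let $\mathrm A_p(V,H)$ be the range of $\Theta$, with the quotient norm. Compactly supported data give compactly supported functions. Such functions are therefore dense, and $\mathrm A_p(V,H)\subseteq C_0(G)$.

**Lemma 3.1.**

1. *Left and right translations act isometrically and strongly continuously on $\mathrm A_p(V,H)$. Complex conjugation is isometric, and inversion in $G$ gives an isometry onto $\mathrm A_{p'}(V,H)$.*
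2. *$\mathrm A_p(V,H)\subseteq\mathrm A_p(G)$ contractively, with isometric equality if $p=2$ or $V=0$.*
3. *If $V=\mathbb R^n$ ($n\ge0$) and $H$ is a Lie group, then $C_c^\infty(G)$ embeds continuously and densely in $\mathrm A_p(V,H)$.*

*Proof.* (1) Translations correspond to letting $\pi_\omega$, or its transpose, act on one factor of $F(\omega)$. The conjugate of (3.1) is $\Theta(\bar\phi,\bar\xi,\bar\eta)$, and its composition with inversion is $\Theta(\phi(-\,\cdot),\eta,\xi)$.

(2) We have $\mathrm A(V)\subseteq \mathrm A_p(V)$ contractively. If $\phi=\alpha\star\beta$ on $V$, then (3.1) equals $(\alpha\otimes\xi)\star(\beta\otimes\eta)$ on $G$, whose Haar measure is $db\,da$. This gives the inclusion. For $p=2$, the Fourier transform in $b$ turns $\rho$ into $\int^\oplus\pi_\omega\,d\omega$, which gives the converse. The case $V=0$ is the definition.

(3) Expansion in Fourier series in charts shows that $C_c^\infty(V\times H\times H)$ embeds continuously in $\mathrm A(V)\widehat\otimes\mathcal N_p$. Fix $\eta\in C_c^\infty(H)$ of integral $1$. A test function $u$ equals $\Theta F$ for $F(c,s,t)=u(t^{-1}c,t^{-1}s)\eta(t)$. Density follows by taking test functions as data in (3.1). ∎

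**Proposition 3.2 (Fusion).** *$\mathrm A_p(V,H)$ is a Banach algebra under pointwise product, and*
$$\Theta(\phi,\xi,\eta)\,\Theta(\phi',\xi',\eta')=\int_H\Theta(\phi\phi'_k,\ \xi\xi'_k,\ \eta\eta'_k)\,dk.\tag{3.2}$$
*It is also a Banach module over $\mathrm A_p(H)$, regarded as an algebra of functions of $a$.*

*Proof.* At each point, (3.2) follows from Fubini's theorem and the substitution $k\mapsto kh^{-1}$. The function $k\mapsto\xi\xi'_k$ has norm $\|\xi\|_p\|\xi'\|_p$ in $L^p(H;L^p(H))$, and similarly for $p'$. Also $\|\phi'_k\|=\|\phi'\|$. By Hölder's inequality, (3.2) is a Bochner integral whose norm is at most the product of the six norms. The same argument with $\phi'=1$ proves the last assertion. ∎

### 3.2 Defining dual convolution

Suppose that $\omega_0\in\widehat V$ has trivial stabilizer and that its orbit has null complement. These are the groups quantized in [BGNT]. They include the affine groups of all local fields, and $M_n(\mathbb R)\rtimes\mathrm{GL}_n(\mathbb R)$.

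Define $|h|$ by $d(\omega h)=|h|\,d\omega$. By uniqueness of Haar measure, we can normalize so that
$$\int_{\widehat V}f(\omega)\,d\omega=\int_Hf(\omega_0h)\,|h|\,dh.$$
For almost every $k\in H$ there is a unique $\sigma(k)\in H$ with
$$\omega_0k+\omega_0\sigma(k)=\omega_0 .$$

**Lemma 3.3.** *For measurable $F\ge0$ on $H\times H$,*
$$\iint F(h_1,h_2)\,dh_1\,dh_2=\iint F(kh,\sigma(k)h)\,\frac{dk}{|\sigma(k)|}\,dh .$$

*Proof.* Put $\omega_i=\omega_0h_i$, so that $dh_1dh_2=|h_1|^{-1}|h_2|^{-1}d\omega_1d\omega_2$. Now write $\omega_1+\omega_2=\omega_0h$ and $\omega_1=\omega_0kh$. Then $d\omega_1d\omega_2=|k||h|^2\,dk\,dh$, while $h_1=kh$ and $h_2=\sigma(k)h$. ∎

Define
$$(\xi\otimes\eta)\boxtimes(\xi'\otimes\eta')=\int_H\big(\xi_k\,\xi'_{\sigma(k)}\big)\otimes\big(\eta_k\,\eta'_{\sigma(k)}\big)\,\frac{dk}{|\sigma(k)|}.\tag{3.3}$$
For $\mathbb R\rtimes\mathbb R^\times$ we have $\sigma(k)=1-k$, and (3.3) is the product of [CG3].

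**Theorem 3.4 (Dual convolution).** *If the orbit of $\omega_0$ is free and conull, then (3.3) makes $\mathcal N_p$ a commutative Banach algebra $\mathcal A_p$, and*
$$\Psi_{\omega_0}:\mathcal A_p\to\mathrm A_p(V,H)$$
*is an isometric algebra isomorphism. In particular $\mathcal A_2\cong\mathrm A(G)$. Conversely, if $\Psi_\omega$ is a bijection of $\mathcal N_p$ onto $\mathrm A_p(V,H)$, then the orbit of $\omega$ is free and conull.*

*Proof.* Write $\Psi=\Psi_{\omega_0}$. Lemma 3.3 gives
$$\int\|\xi_k\xi'_{\sigma(k)}\|_p^p\,\frac{dk}{|\sigma(k)|}=\|\xi\|_p^p\|\xi'\|_p^p,$$
and likewise for $p'$. So, as in [CG3], Hölder's inequality shows that $\boxtimes$ extends to a contractive bilinear map. The same lemma, with the identity $\omega_0kh+\omega_0\sigma(k)h=\omega_0h$, gives $\Psi(T\boxtimes T')=\Psi T\cdot\Psi T'$.

Let $T=\sum\xi_n\otimes\eta_n$, with kernel $T(s,t)=\sum\xi_n(s)\eta_n(t)$. For each $a$, the function $\Psi T(\cdot,a)$ is the Fourier transform of the image of the measure $T(ha,h)\,dh$ under the injective map $h\mapsto\omega_0h$. If $\Psi T=0$, the kernel therefore vanishes almost everywhere, and $T=0$ by the approximation property of $L^p$. Thus $\Psi$ is injective. It follows that $\boxtimes$ is commutative and associative.

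Put $\tau_k(\xi\otimes\eta)=c(k)\,\xi_{k^{-1}}\otimes\eta_{k^{-1}}$, where $c(k)>0$ is the modular factor making $\tau_k$ isometric. A change of variable gives $\Psi_{\omega k}=\Psi_\omega\tau_k$ for all $\omega$. Hence $\Theta=\Psi\Sigma$, where
$$\Sigma F=\int_H\tau_kF(\omega_0k)\,|k|\,dk.$$
The contraction $\Sigma$ maps the unit ball onto the unit ball: take $F(\omega_0k)=f(\omega_0k)\tau_k^{-1}T$, with $f$ a probability density. So $\Psi$ is an isometry onto $\mathrm A_p(V,H)$.

Conversely, if $\Psi_\omega$ is injective and $\omega k=\omega$, then $\tau_k$ is the identity, so $k=e$. On $V$, functions in the range of $\Psi_\omega$ are Fourier transforms of measures carried by $\omega H$. Since the restrictions of $\mathrm A_p(V,H)$ exhaust $\mathrm A(V)$, surjectivity forces $\omega H$ to be conull. ∎

### 3.3 Basic properties of the algebra

We now drop the hypothesis on orbits.

**Theorem 3.5.** *The algebra $\mathrm A_p(V,H)$ is regular and Tauberian, and its characters are the evaluations at points of $G$. It has a bounded approximate identity if and only if $H$ is amenable.*

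*Proof.* *Cutoffs.* We have seen that compactly supported functions are dense. Nonnegative data in (3.1) give an element $v\ge0$ of integral $1$, supported in any prescribed compact neighbourhood $W$ of $e$. For compact $K$, the element $\int_{WK^{-1}}v_y\,dy$ equals $1$ on $K$ and vanishes off $KW^{-1}W$. This provides partitions of unity, and proves regularity once the characters are known.

*Characters.* Let $\gamma$ be a character. By a partition of unity, there is a point each of whose neighbourhoods supports a function not annihilated by $\gamma$. Translate this point to $e$. Then $\gamma(v)=1$ whenever $v=1$ near $e$.

Let $W$ be a compact neighbourhood of $e$ in $H$, and let $W'\supseteq W$ be open with $|W'|\le2|W|$. Put $\xi=|W|^{-1/p}1_{W'}$ and $\eta=|W|^{-1/p'}1_W$. The same construction in $V$ gives $\phi\in\mathrm A(V)$ with small support, norm at most $2$, and $\phi=1$ near $0$. Then $v=\Theta(\phi,\xi,\eta)$ equals $1$ near $e$. For $u=\Theta(\phi',\xi',\eta')$ with $\xi',\eta'\in C_c(H)$, formula (3.2) gives
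$$uv-u(e)v=\int_H\Big[\Theta(\phi\phi'_k,\xi\xi'_k,\eta\eta'_k)-\Theta\big(\phi'(0)\phi,\ \xi'(k)\xi,\ \eta'(k)\eta\big)\Big]dk .$$
Let $W'$ and $\operatorname{supp}\phi$ shrink to the identity along a sequence. The integrand stays bounded and vanishes off a fixed compact set. It tends to $0$ in norm for each $k$, by continuity of $\xi',\eta'$ and synthesis at $0$ in $\mathrm A(V)$. Applying $\gamma$ gives $\gamma(u)=u(e)$, and such $u$ span a dense subspace.

*Approximate identities.* Restriction to $H$ maps our algebra onto $\mathrm A_p(H)$, so amenability is necessary. Suppose $H$ is amenable. Consider finitely many $u=\Theta(\phi,\xi,\eta)$ with data of norm $1$, all the $\xi,\eta$ being supported in a compact set $K\ni e$. Leptin's condition gives a compact $F$ of positive measure with $|FKK^{-1}|\le(1+\varepsilon)|F|$. Since $\{\phi_{k^{-1}}:k\in F\}$ is compact in $\mathrm A(V)$, there is $\phi'$ of norm $1$ with $\|\phi\phi'_k-\phi\|\le\varepsilon$ for all $k\in F$ and each of our $\phi$.

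Put $v=|F|^{-1}\Theta(\phi',1_{FK},1_{FK})$, so that $\|v\|\le1+\varepsilon$. In formula (3.2) for $uv$, the integrand equals $|F|^{-1}\Theta(\phi\phi'_k,\xi,\eta)$ on $F$. It has norm at most $|F|^{-1}$ everywhere and vanishes off $FKK^{-1}$. Hence $\|uv-u\|\le2\varepsilon$. ∎

## 4. Derivations and the Kirillov form

**Notation.** In Sections 4 and 5, $G$ is a second countable Lie group of dimension $d$. Elements of $\mathfrak g$ act as left invariant vector fields. Constants implied by $\lesssim$ and $\asymp$ may depend on $G$, on $p$, on fixed compact sets and on orders of differentiation. They never depend on points of $\mathfrak g^*$.

### 4.1 Reduction to invariant vector fields

Let $\mathcal B$ be $\mathrm A_p(G)$, or $\mathrm A_p(\mathbb R^n,H)$ when $G=\mathbb R^n\rtimes H$. Let $\mathfrak d(\mathcal B)$ be the space of $X\in\mathfrak g$ such that, for every compact $K$,
$$\Big|\int_G(Xu)\,v\Big|\le C_K\|u\|_{\mathcal B}\|v\|_{\mathcal B}\qquad(u,v\text{ smooth and supported in }K).\tag{4.1}$$
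Derivations of this form go back to Johnson [Jo].

**Lemma 4.1.** *$\mathfrak d(\mathcal B)$ is an ideal, and is unchanged when $p$ is replaced by $p'$. The algebra $\mathcal B$ is weakly amenable if and only if $\mathfrak d(\mathcal B)=0$.*

*Proof.* Let $\mathcal M$ be the set of all smooth complex vector fields satisfying (4.1). By Lemma 3.1, it is a $C^\infty(G)$-module, membership is a local condition, and it is invariant under translations and complex conjugation. Let $\mathfrak e\subseteq\mathfrak g_{\mathbb C}$ be its space of values at $e$. In the left trivialization every member of $\mathcal M$ is $\mathfrak e$-valued, and near each point some members form a frame for $\mathfrak e$. Thus $\mathcal M=C^\infty(G;\mathfrak e)$ and $\mathfrak e=\mathfrak d(\mathcal B)_{\mathbb C}$. Invariance under inner automorphisms makes this an ideal. Inversion exchanges the modules for $p$ and $p'$, and acts as $-1$ on $T_eG$. This proves the first sentence.

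If $0\ne X\in\mathfrak d(\mathcal B)$ and $0\neq\chi\in C_c^\infty(G)$, then $\int(Xu)v\chi$ extends to a nonzero derivation.

Conversely, let $\Phi\neq0$ be a derivation. Let $v$ be a test function supported in a chart with coordinates $x_i$, which we cut off away from $\operatorname{supp}v$. By (2.1) and locality, $\Phi(u,v)=\sum_i\Phi(x_i,v\,\partial_iu)$ when $u$ is a polynomial near $\operatorname{supp}v$. By density this holds for every test function $u$. Hence
$$\Phi(u,v)=\sum_iS_i\big((X_iu)v\big)\qquad(u,v\in C_c^\infty(G)),$$
where $(X_i)$ is a basis of $\mathfrak g$ and the $S_i$ are distributions, not all zero. For $f\in C_c^\infty(G)$, the bounded form $\int f(y)\Phi(u_y,v_y)\,dy$ has the same shape, with each $S_i$ replaced by its smoothing by $f$. For suitable $f$, this gives a nonzero member of $\mathcal M$. ∎

### 4.2 A family of norms on the Lie algebra

Identify $\mathfrak g^*$ with $\mathfrak g$ by the inner product, whose norm is $|\cdot|$. Put
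$$Q_\ell=(I+B_\ell^*B_\ell)^{1/2},\qquad\|Y\|_\ell=|Q_\ell^{1/2}Y|,\qquad\|m\|_\ell^*=|Q_\ell^{-1/2}m| .$$
These two norms are dual. Their unit balls have volumes proportional to $\nu(\ell)^{-1}$ and $\nu(\ell)$ respectively. Write $x\ell=\ell\circ\operatorname{Ad}(x)^{-1}$.

**Lemma 4.2.**

1. *We have $|Y|\le\|Y\|_\ell$, $\ |\ell([Y,Z])|\le\|Y\|_\ell\|Z\|_\ell$, and $\|[Y,Z]\|_\ell\lesssim\|Y\|_\ell|Z|+|Y|\,\|Z\|_\ell$.*
2. *For $x$ in a compact set, $\|\operatorname{Ad}(x)Y\|_{x\ell}\asymp\|Y\|_\ell$.*
3. *If $R=1+\|\ell'-\ell\|_\ell^*$, then $R^{-1}\|Y\|_\ell\lesssim\|Y\|_{\ell'}\lesssim R\,\|Y\|_\ell$.*

*Proof.* Write $B=B_\ell$ and $Q=Q_\ell$. Let $(e_i)$ be an orthonormal basis with $Qe_i=a_ie_i$. We use $|QY|^2=|Y|^2+|BY|^2$ and $\|Y\|_\ell^2\le|QY||Y|$.

(1) The first two inequalities hold because $Q\ge I$, and $Q$ commutes with $B$ and satisfies $\|Q^{-1}B\|\le1$. The Jacobi identity gives $|B[Y,Z]|\lesssim|BY||Z|+|Y||BZ|$. Hence $\|[e_i,e_j]\|_\ell^2\lesssim a_i+a_j$, and the third inequality follows by expanding $Y$ and $Z$.

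(2) The definition of $B$ gives $|Q_{x\ell}\operatorname{Ad}(x)Y|\lesssim|QY|$, so $\|\operatorname{Ad}(x)e_i\|_{x\ell}^2\lesssim a_i$. This proves one inequality. For the other, use $x^{-1}$.

(3) For $\tau\ge1$ put $S_\tau=(\tau^2+B^*B)^{1/2}$, so that $Q\le S_\tau\le\tau Q$ and $S_\tau\ge\tau$. Primes denote the same objects for $\ell'$. Write
$$\tau+B=S_\tau^{1/2}O_\tau S_\tau^{1/2},\qquad \tau+B'=S_\tau^{1/2}(O_\tau+E_\tau)S_\tau^{1/2}.$$
Here $O_\tau$ is orthogonal. Since $|\langle(B'-B)Y,Z\rangle|\le R\|[Y,Z]\|_\ell$, part (1) gives $\|E_\tau\|\lesssim R\tau^{-1/2}$.

Let $t=C_0R^2$ with $C_0$ large. For $\tau\ge t$ we then have $\|(O_\tau+E_\tau)^{-1}-O_\tau^{-1}\|\le2\|E_\tau\|$. The symmetric part of $(\tau+B)^{-1}$ is $\tau S_\tau^{-2}$, and similarly for $B'$. Therefore
$$|\langle(S_\tau'^{-2}-S_\tau^{-2})Y,Y\rangle|\lesssim R\tau^{-3/2}\langle S_\tau^{-1}Y,Y\rangle\le R\tau^{-3/2}\langle S_t^{-1}Y,Y\rangle .$$
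Now $S_t^{-1}=\frac2\pi\int_0^\infty S_\tau^{-2}\,ds$, where $\tau=\sqrt{t^2+s^2}$. Integration gives
$$|\langle(S_t'^{-1}-S_t^{-1})Y,Y\rangle|\lesssim Rt^{-1/2}\langle S_t^{-1}Y,Y\rangle.$$
For large $C_0$ it follows that $\frac12S_t\le S_t'\le2S_t$. Hence $Q'\le2tQ$ and $Q\le2tQ'$. ∎

Put $F_\pm(z)=\pm z/(e^{\pm z}-1)$. The derivatives at $t=0$ of $\log(e^{tZ}e^Y)$ and $\log(e^Ye^{tZ})$ are $F_+(\operatorname{ad}Y)Z$ and $F_-(\operatorname{ad}Y)Z$ respectively. Iterating Lemma 4.2(1) gives
$$\|(\operatorname{ad}Y)^kZ\|_\ell\le C^k\big(|Y|^k\|Z\|_\ell+|Y|^{k-1}\|Y\|_\ell|Z|\big)\qquad(k\ge1).$$
Summing power series, we find a small $r_0\in(0,1)$, independent of $\ell$, with the following property. For $Y\in\mathfrak g_{\mathbb C}$ with $|Y|\le2r_0$, the vector $W=F_\pm(\operatorname{ad}Y)Z$ satisfies
$$\|W\|_\ell\lesssim\|Z\|_\ell+\|Y\|_\ell|Z|,\qquad|\ell(W-Z)|\lesssim\|Y\|_\ell\big(\|Z\|_\ell+\|Y\|_\ell|Z|\big).\tag{4.2}$$
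For the second estimate, write $W-Z=[Y,W']$ and bound $W'$ in the same way as $W$. We also take $r_0$ so small that $\exp$ is a chart on the real ball of radius $2r_0$.

### 4.3 An obstruction to boundedness

By Lemma 4.2(1), a small $\|\cdot\|_\ell$-ball exponentiates to an approximate subgroup on which $e^{i\ell}$ is an approximate character. We use this to build test functions for (4.1).

**Proposition 4.3.** $\mathfrak d(\mathrm A_p(G))\subseteq\mathfrak g_q$.

*Proof.* By Lemma 4.1 we may assume $p\le2$, so that $q=p'$. Fix $\ell$, and write $\nu=\nu(\ell)$ and $\mathfrak d=\mathfrak d(\mathrm A_p(G))$. For small $s$, put $\Omega_s=\exp\{Y:\|Y\|_\ell\le s\}$, and define $\chi(e^Y)=e^{i\ell(Y)}$ near $e$.

If $\|Y\|_\ell,\|Z\|_\ell\le s$, the Baker–Campbell–Hausdorff series gives
$$\log(e^Ye^Z)=Y+Z+[Y,Y']+[Z,Z'],\qquad\|Y'\|_\ell,\|Z'\|_\ell\lesssim s .$$
So we can fix a small $r$, independent of $\ell$, such that $\Omega_s\Omega_s\subseteq\Omega_{3s}$ for $s\le3r$, and
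$$|\chi(yz)-\chi(y)\chi(z)|\le\tfrac12\qquad(y,z\in\Omega_r).$$
Both $\Omega_r$ and $\Omega_{9r}$ have measure $\asymp\nu^{-1}$.

Fix a nonzero test function $\theta\ge0$ supported in $\{|Y|<r\}$, and put $f(e^Y)=e^{i\ell(Y)}\theta(Q_\ell^{1/2}Y)$. Then $\|f\|_1\asymp\nu^{-1}$ and $\|f\|_p\asymp\nu^{-1/p}$. By (4.2),
$$\|Xf-i\ell(X)f\|_1\lesssim\|X\|_\ell\,\nu^{-1}.$$

In a fixed compact neighbourhood of $e$, choose a maximal family $x_1,\dots,x_m$ with the sets $x_j\Omega_{3r}$ disjoint. The sets $x_j\Omega_{9r}$ cover that neighbourhood, so $m\gtrsim\nu$. Define $g(yx_j^{-1})=\overline{\chi(y)}$ for $y\in\Omega_{3r}$, and $g=0$ elsewhere. Then $u=f\star g$ is smooth and supported in a fixed compact set, and
$$\|u\|_{\mathrm A_p}\lesssim\nu^{-1/p},\qquad|u|\lesssim\nu^{-1},\qquad|Xu-i\ell(X)u|\lesssim\|X\|_\ell\,\nu^{-1}.$$
For $z\in\Omega_r$ we have
$$|u(x_jz^{-1})|=\Big|\int f(y)\overline{\chi(yz)}\,dy\Big|\ge\tfrac12\|f\|_1 .$$
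Hence $\|u\|_2^2\gtrsim\nu^{-2}$. Taking $v=\bar u$ in (4.1), we obtain for unit vectors $X\in\mathfrak d$
$$|\ell(X)|\lesssim\nu^{2-2/p}+\|X\|_\ell=\nu^{2/q}+\|X\|_\ell .$$

Let $\mu$ be the Euclidean norm of $\ell|_{\mathfrak d}$. Since $\mathfrak d$ is an ideal, $\|X\|_\ell^2\le1+|B_\ell X|\lesssim1+\mu$. Thus $\mu\lesssim\nu^{2/q}+(1+\mu)^{1/2}$. As $\nu\ge1$, this gives $\mu\lesssim\nu^{2/q}$. ∎

## 5. Constructing derivations

We prove the converse by decomposing $L^2(G)$ into pieces localized near points of $\mathfrak g^*$. The idea of such localized vectors comes from the quantitative orbit method of Nelson and Venkatesh [NV, Ne]. Here the shape of each piece is set by $\|\cdot\|_\ell$, which gives estimates uniform in $\ell$ for every Lie algebra.

### 5.1 Localized vectors

Put $D_Z^\ell=Z-i\ell(Z)$. For a smooth vector $\xi$ of the unitary representation $\rho$ on $L^2(G)$, define
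$$M_{\ell,N}(\xi)=\sup\big\{\|D^\ell_{Z_1}\cdots D^\ell_{Z_k}\xi\|_2:\ 0\le k\le N,\ \|Z_i\|_\ell\le1\big\}.$$
We measure separation in $\mathfrak g^*$ by
$$\delta=\delta(\ell,\ell')=1+\sup_{Z\neq0}\frac{|(\ell-\ell')(Z)|}{\|Z\|_\ell+\|Z\|_{\ell'}} .$$
By the Hahn–Banach theorem, $\ell-\ell'=m+m'$ with $\|m\|_\ell^*,\|m'\|_{\ell'}^*\le\delta$. Apply Lemma 4.2(3) twice, through the point $\ell-m=\ell'+m'$. This gives
$$\delta^{-2}\|\cdot\|_\ell\lesssim\|\cdot\|_{\ell'}\lesssim\delta^2\|\cdot\|_\ell,\qquad\|\ell-\ell'\|_\ell^*\lesssim\delta^3,\qquad\nu(\ell)\lesssim\delta^{2d}\nu(\ell').\tag{5.1}$$

**Lemma 5.1.**

1. *For every $N$, $\ |\langle\xi,\xi'\rangle|\lesssim\delta(\ell,\ell')^{-N}M_{\ell,N}(\xi)\,M_{\ell',N}(\xi')$.*
2. *If $N>3d$, $K$ is compact and $f$ is supported in $K$, then*
$$\|\xi\star f\|_{L^2(K)}\lesssim\nu(\ell)^{-1/q}M_{\ell,N}(\xi)\,\|f\|_{q'} .$$

*Proof.* (1) Iterate $N$ times the identity
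$$i(\ell'-\ell)(Z)\langle\xi,\xi'\rangle=\langle D_Z^\ell\xi,\xi'\rangle+\langle\xi,D_Z^{\ell'}\xi'\rangle,$$
optimize over $Z$, and combine the result with the Cauchy–Schwarz bound.

(2) Let $x=e^Y$ with $|Y|\le r_0$. Put $Z'=Q_\ell^{-1}B_\ell Y$ and $Z=F_-(\operatorname{ad}Y)Z'$. Then $|Z'|\le1$ and $\|Z'\|_\ell\le\|Y\|_\ell$, so $\|Z\|_\ell\lesssim\|Y\|_\ell$ by (4.2). Moreover,
$$(\ell-x\ell)(Z)=\ell([Y,Z'])=\langle(Q_\ell-Q_\ell^{-1})Y,Y\rangle\ge\|Y\|_\ell^2-1 .$$
Consequently
$$1+\|Y\|_\ell\lesssim1+\|\ell-x\ell\|_\ell^*\lesssim\delta(\ell,x\ell)^3.$$
Lemma 4.2(2) gives $M_{x\ell,N}(\rho(x)\xi)\lesssim M_{\ell,N}(\xi)$. So by (1),
$$\int_{|Y|\le r_0}|\langle\rho(e^Y)\xi,\xi\rangle|\,dY\lesssim M_{\ell,N}(\xi)^2\int_{\mathfrak g}(1+\|Y\|_\ell)^{-N/3}\,dY\lesssim\frac{M_{\ell,N}(\xi)^2}{\nu(\ell)} .$$

Cover $K$ by finitely many compact sets $K_0$ with $K_0^{-1}K_0\subseteq\exp\{|Y|\le r_0\}$. Let $T:L^2(G)\to L^2(K_0)$ be the map $f\mapsto\xi\star f$. The kernel of $TT^*$ is $\langle\rho(y^{-1}x)\xi,\xi\rangle$, so Schur's test proves the claim for $q=2$. Minkowski's inequality gives $\|\xi\star f\|_2\lesssim\|\xi\|_2\|f\|_1$, which is the claim for $q=\infty$. The Riesz–Thorin theorem gives the remaining cases. ∎

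### 5.2 A decomposition of the identity

For a test function $\psi$ on $\mathfrak g$, write $\rho[\psi]=\int\psi(Y)\rho(e^Y)\,dY$. Given points $\ell_j$, we abbreviate $\nu_j=\nu(\ell_j)$, $M_{j,N}=M_{\ell_j,N}$ and $\delta_{jk}=\delta(\ell_j,\ell_k)$.

**Lemma 5.2.** *There are points $\ell_j\in\mathfrak g^*$ and operators $T_j=\rho[\psi_j]$, with $\psi_j$ supported in $\{|Y|\le r_0\}$, such that:*

1. *$\sup_j\sum_k\delta_{jk}^{-L}<\infty$ for $L>5d$;*
2. *$\sum_j\langle T_j\xi,\eta\rangle=\langle\xi,\eta\rangle$ for smooth vectors $\xi$ and all $\eta\in L^2(G)$;*
3. *$\sum_jM_{j,N}(T_j\xi)^2\lesssim\|\xi\|_2^2$ for every $N$ and all $\xi\in L^2(G)$.*

*Proof.* By Lemma 4.2(3), the norms $\|\cdot\|_\ell^*$ form a slowly varying metric on $\mathfrak g^*$. By [Hö, Lemma 18.4.4], there are balls $\mathcal U_j=\{\ell:\|\ell-\ell_j\|_{\ell_j}^*<c\}$ with bounded overlap, and a smooth partition of unity $(\chi_j)$ subordinate to them. The derivatives of $\chi_j$ of each order, measured in $\|\cdot\|^*_{\ell_j}$, are bounded uniformly in $j$. Fix a test function $\beta$ supported in $\{|Y|\le r_0\}$ with $\beta(0)=1$, and put
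$$\psi_j(Y)=(2\pi)^{-d}\beta(Y)\int\chi_j(\ell)e^{-i\ell(Y)}\,d\ell .$$
Fourier inversion, applied to $\beta(Y)\langle\rho(e^Y)\xi,\eta\rangle$, gives (2).

Suppose $\delta_{jk}\le R$. By (5.1), $\mathcal U_k$ has volume $\gtrsim R^{-2d}\nu_j$ and lies in the $\|\cdot\|_{\ell_j}^*$-ball of radius $CR^3$ about $\ell_j$. By bounded overlap, there are $O(R^{5d})$ such $k$. This proves (1).

Call a family $(\varphi_j)$ *admissible* if its members are supported in $\{|Y|\le r_0\}$ and
$$\varphi_j(Y)=\nu_j\,e^{-i\ell_j(Y)}\,\theta_j(Q_{\ell_j}^{1/2}Y),$$
with $(\theta_j)$ bounded in the Schwartz space. The family $(\psi_j)$ is admissible. Admissible families are bounded in $L^1$. They are preserved by $\varphi\mapsto\overline{\varphi(-\,\cdot)}$, which corresponds to taking adjoints.

They are also preserved by applying $D_Z^{\ell_j}$, uniformly over choices of $Z=Z_j$ with $\|Z\|_{\ell_j}\le1$. Indeed, write $\varphi_j=e^{-i\ell_j}\vartheta$ and $W(Y)=F_+(\operatorname{ad}Y)Z$. Integration by parts gives
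$$D_Z^{\ell_j}\rho[\varphi_j]=\rho\Big[e^{-i\ell_j}\big(i\ell_j(W-Z)\,\vartheta-\operatorname{div}(\vartheta W)\big)\Big].$$
By (4.2), $\|W\|_{\ell_j}$ and $|\ell_j(W-Z)|$ are $O((1+\|Y\|_{\ell_j})^2)$ for complex $Y$ with $|Y|\le2r_0$. Since $|\cdot|\le\|\cdot\|_{\ell_j}$, Cauchy's estimates give the same bound on $\{|Y|\le r_0\}$ for all their derivatives in the coordinates $Q_{\ell_j}^{1/2}Y$. So the new family is admissible.

Now let $S_j=\rho[\varphi_j]$ for any admissible family. We have shown that $M_{j,L}(S_j^*\zeta)\lesssim\|\zeta\|_2$ for every $L$. Lemma 5.1(1) therefore gives $\|S_jS_k^*\|\lesssim\delta_{jk}^{-L}$. By (1) and Schur's test, the operator matrix $(S_jS_k^*)$ is bounded. Equivalently, $\sum_j\|S_j\xi\|_2^2\lesssim\|\xi\|_2^2$.

Apply this to $S_j=D_{Z_1}^{\ell_j}\cdots D_{Z_k}^{\ell_j}T_j$, with the $Z_i$ drawn from a $\|\cdot\|_{\ell_j}$-orthonormal basis. Summing over the finitely many words of length at most $N$ gives (3). ∎

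### 5.3 Boundedness of the derivation

**Proposition 5.3.** $\mathfrak g_q\subseteq\mathfrak d(\mathrm A_p(G))$.

*Proof.* By Lemma 4.1 we may now assume $p=q\ge2$. Fix $N>6d+1$, and put
$$a_j(u)=\nu_j^{1/q}M_{j,N}(T_ju).$$
First let $u=g\star f$, with $g\in L^q$ and $f\in L^{q'}$ supported in a fixed compact set. The operators $T_j$ and $D_Z^{\ell_j}$ act on $u$ through the factor $g$, and the functions $T_ju$ are supported in a fixed compact set. So Lemma 5.1(2) gives
$$a_j(u)\lesssim M_{j,2N}(T_jg)\,\|f\|_{q'}.$$
By Lemma 5.2(3), the $\ell^2$-norm of $(a_j(u))$ is $\lesssim\|g\|_2\|f\|_{q'}\lesssim\|g\|_q\|f\|_{q'}$. Each $a_j$ is a continuous seminorm on $L^2(G)$, so (L) yields
$$\Big(\sum_ja_j(u)^2\Big)^{1/2}\le C_K\|u\|_{\mathrm A_q(G)}\qquad(\operatorname{supp}u\subseteq K).\tag{5.2}$$

Let $X\in\mathfrak g_q$. If $\|m\|_{\ell_j}^*\le1$, then $\nu(\ell_j+m)\asymp\nu_j$ by Lemma 4.2(3), and so $|(\ell_j+m)(X)|\lesssim\nu_j^{2/q}$. Taking the supremum over $m$ gives
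$$|\ell_j(X)|+\|X\|_{\ell_j}\lesssim\nu_j^{2/q}.$$
Hence $M_{j,N-1}(XT_ju)\lesssim\nu_j^{1/q}a_j(u)$. For test functions $u,v$, Lemmas 5.2(2) and 5.1(1), together with (5.1), now give
$$|\langle Xu,v\rangle|\le\sum_{j,k}|\langle XT_ju,T_kv\rangle|\lesssim\sum_{j,k}\delta_{jk}^{\,1-N}\Big(\frac{\nu_j}{\nu_k}\Big)^{1/q}a_j(u)a_k(v)\lesssim\sum_{j,k}\delta_{jk}^{\,d+1-N}a_j(u)a_k(v).$$
Schur's test, Lemma 5.2(1) and (5.2) give (4.1). ∎

## 6. The range of weak amenability

### 6.1 The critical exponent

By the Cauchy–Binet formula, $\nu(\ell)^4$ is the sum of the squares of all minors of $B_\ell$, including the empty minor $1$. This has three consequences.

- $\mathfrak g_q$ does not depend on the inner product, and $\mathfrak h_q\subseteq\mathfrak g_q$ for every subalgebra $\mathfrak h$.
- $(\mathfrak g\oplus\mathfrak h)_q=\mathfrak g_q\oplus\mathfrak h_q$, so $\kappa(\mathfrak g\oplus\mathfrak h)=\max(\kappa(\mathfrak g),\kappa(\mathfrak h))$.
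- Let $m=\operatorname{rank}B_\ell$, the dimension of the coadjoint orbit of $\ell$. Then $\nu(t\ell)$ grows like $t^{m/2}$, so
$$\operatorname{rank}B_\ell<q\ \Longrightarrow\ \ell(\mathfrak g_q)=0.\tag{6.1}$$

**Lemma 6.1.** *We have $\mathfrak g_2=[\mathfrak g,\mathfrak g]$. If $\mathfrak g$ is nonabelian, then $\kappa(\mathfrak g)$ is a rational number in $[2,\dim\mathfrak g]$. For $q\geq2$, we have $\mathfrak g_q\ne0$ if and only if $q\le\kappa(\mathfrak g)$.*

*Proof.* The nonzero singular values of a skew operator occur in pairs, so $\nu(\ell)\ge\|B_\ell\|$. Thus $[\mathfrak g,\mathfrak g]\subseteq\mathfrak g_2$. The reverse inclusion and the bound $\kappa\le\dim\mathfrak g$ follow from (6.1).

For $X\ne0$, the function $t\mapsto\inf\{\nu(\ell)^2:\ell(X)=t\}$ is semialgebraic and at least $1$. It is therefore asymptotic to $ct^{b(X)}$ as $t\to\infty$, with $c>0$ and $b(X)$ rational. We have $X\in\mathfrak g_q$ exactly when $q\le b(X)$. Since the $\mathfrak g_q$ form a decreasing family of subspaces, $b$ takes only finitely many values in $[2,\infty)$. The largest is $\kappa(\mathfrak g)$. ∎

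### 6.2 Lie groups and dual convolution

**Theorem 6.2.** *Let $G$ be a second countable Lie group. Let $\mathcal B$ be $\mathrm A_p(G)$, or $\mathrm A_p(\mathbb R^n,H)$ when $G=\mathbb R^n\rtimes H$. Then $\mathfrak d(\mathcal B)=\mathfrak g_q$. Consequently $\mathcal B$ is weakly amenable if and only if $\max(p,p')>\kappa(\mathfrak g)$.*

*Proof.* For $\mathrm A_p(G)$, combine Propositions 4.3 and 5.3. The last sentence will follow in both cases from Lemmas 4.1 and 6.1.

Let $V=\mathbb R^n$ and $\mathcal B=\mathrm A_p(V,H)$. We may assume $p\le2$. Lemma 3.1(2) gives $\mathfrak g_q\subseteq\mathfrak d(\mathcal B)$. Conversely, suppose $X+X'\in\mathfrak d(\mathcal B)$, with $X\in V$ and $X'\in\mathfrak h$.

Given a compact $K\subseteq H$, choose $\chi_0,\chi_1\in C_c^\infty(G)$ with $\int\chi_0(b,a)\,db=1$ for $a\in K$, and $\chi_1=1$ near $\operatorname{supp}\chi_0$. Test (4.1) on $w_1(a)\chi_1$ and $w_0(a)\chi_0$, where $w_0,w_1$ are smooth and supported in $K$. The integral equals $\int_H(X'w_1)w_0$. By the module property in Proposition 3.2,
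$$X'\in\mathfrak d(\mathrm A_p(H))=\mathfrak h_q\subseteq\mathfrak g_q.$$
Hence $X\in\mathfrak d(\mathcal B)$, and it remains to show that $X\in\mathfrak g_q$.

Take $V\perp\mathfrak h$. Given $\ell\in\mathfrak g^*$, let $\omega=\ell|_V$, and define $P_\omega:\mathfrak h\to V^*$ by $Y\mapsto\omega\circ Y$. Since $V$ is abelian, the square of each minor of $P_\omega$ is a principal minor of $B_\ell$. Therefore
$$\det(I+P_\omega^*P_\omega)^{1/2}\lesssim\nu(\ell).\tag{6.2}$$
For a fixed small $r$, put
$$E=\exp\{Y\in\mathfrak h:|Y|^2+|P_\omega Y|^2\le r^2\}.$$
Then $\nu(\ell)^{-1}\lesssim|E|\lesssim1$ by (6.2). The exponential series gives $|\omega k-\omega|\lesssim1$ for $k\in E$.

Fix $\phi\in C_c^\infty(V)$ equal to $1$ near $0$, and $\eta\in C_c^\infty(H)$ equal to $1$ near $\exp\{|Y|\le r\}$. Put $u=\Theta(e^{i\omega}\phi,1_E,\eta)$, so that $\|u\|_{\mathcal B}\lesssim|E|^{1/p}$. In terms of $c=a^{-1}b$,
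$$u(b,a)=e^{i\omega(c)}\int_Ee^{i(\omega k-\omega)(c)}\phi(kc)\,\eta(ka^{-1})\,dk,$$
and $X$ acts as the directional derivative in $c$. Thus $u$ is smooth and supported in a fixed compact set, with
$$|u|\lesssim|E|,\qquad|Xu-i\omega(X)u|\lesssim|E|.$$
Also $|u|\ge|E|/2$ on a fixed neighbourhood of $e$. Taking $v=\bar u$ in (4.1) gives
$$|\ell(X)|=|\omega(X)|\lesssim1+|E|^{2/p-2}\lesssim\nu(\ell)^{2/q}.\qquad∎$$

The theorem covers every algebra $\mathcal A_p$ of Theorem 3.4 with $V=\mathbb R^n$. Indeed, $H$ then injects continuously into $\mathrm{GL}_n(\mathbb R)$, so it is a Lie group.

**Proposition 6.3 (Some critical exponents).**

1. *If $H\subseteq\mathrm{GL}_n(\mathbb R)$ is closed and its nonzero dual orbits are all open, then $\kappa(\mathbb R^n\rtimes\mathfrak h)=2n$.*
2. *The Heisenberg algebra of dimension $2n+1$ has $\kappa=2n$.*
3. *For simple $\mathfrak g$, $\kappa(\mathfrak g)$ is the least dimension of a nonzero coadjoint orbit. In particular $\kappa(\mathfrak{su}(n))=2n-2$.*

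*Proof.* (1) The map $P_\omega$ is onto for $\omega\neq0$. Compactness of the sphere and (6.2) give $\nu(\ell)\gtrsim|\omega|^n$, so $V\subseteq\mathfrak g_{2n}$. If $\ell$ vanishes on $\mathfrak h$, then $\operatorname{rank}B_\ell\le2n$. For $q>2n$, (6.1) therefore places the ideal $\mathfrak g_q$ inside $\mathfrak h$. Such an ideal acts trivially on $V$, so it is zero.

(2) Here $[\mathfrak g,\mathfrak g]=\mathbb RZ$ and $\nu(\ell)=(1+\ell(Z)^2)^{n/2}$ in the standard basis.

(3) Let $m$ be the least dimension. Compactness of the sphere gives $\nu(\ell)\gtrsim|\ell|^{m/2}$, so $\mathfrak g_m=\mathfrak g$. For $q>m$, the ideal $\mathfrak g_q$ is proper by (6.1), hence zero. The smallest nonzero orbits of $\mathrm{SU}(n)$ are copies of $\mathbb{CP}^{n-1}$. ∎

**Corollary 6.4.** *The dual convolution algebra $\mathcal A_p$ of $\mathbb R\rtimes\mathbb R^\times$ is weakly amenable if and only if $p\ne2$. That of $\mathbb C\rtimes\mathbb C^\times$ is weakly amenable if and only if $p\notin[4/3,4]$.*

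### 6.3 Locally compact groups

We use two structure theorems, as Losert does for $p=2$.

- Every locally compact group is locally isomorphic to $L\times K$, with $L$ a connected Lie group and $K$ compact. This is the Gluškov–Iwasawa theorem; see [Mi].
- A compact connected group is the quotient of $Z\times\prod_iS_i$ by a totally disconnected central subgroup, where $Z$ is compact abelian and the $S_i$ are compact simple Lie groups [HM, Chapter 9].

**Theorem 6.5.** *Let $G$ be any locally compact group, and let $1<p<\infty$. Then $\mathrm A_p(G)$ is weakly amenable if and only if $\max(p,p')>\kappa(G)$.*

*Proof.* Weak amenability is invariant under local isomorphism by Lemma 2.1. So is $\kappa(G)$, since local homomorphisms from simply connected Lie groups extend. We may thus assume $G=L\times K$.

Let $N$ run through the closed normal subgroups of $K$ with Lie quotient, and put $\mathfrak k_N=\operatorname{Lie}(K/N)$. Apply the second structure theorem to $K_e$. Each $\mathfrak k_N$ is the direct sum of an abelian algebra and finitely many of the $\mathfrak s_i=\operatorname{Lie}S_i$. Each $\mathfrak s_i$ is the Lie algebra of a closed subgroup of $K$.

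If $S\to G$ has discrete kernel, the kernels of the maps $\operatorname{Lie}S\to\mathfrak l\oplus\mathfrak k_N$ form a downward directed family with zero intersection. One of them is therefore zero. It follows that
$$\kappa(G)=\sup_N\kappa(\mathfrak l\oplus\mathfrak k_N)=\max\Big(\kappa(\mathfrak l),\ \sup_i\kappa(\mathfrak s_i)\Big).$$

Suppose $q>\kappa(G)$. By Theorem 6.2, each $\mathrm A_p(L\times K/N)$ is weakly amenable. These algebras form a directed family of subalgebras of $\mathrm A_p(G)$, and averaging over $N$ shows that their union is dense. Hence every bounded form satisfying (2.1) vanishes.

Suppose $q\le\kappa(G)$. The numbers $\kappa(\mathfrak s_i)$ are integers, so their supremum is attained if it is finite. Thus $G$ has a closed connected Lie subgroup $S$ with $q\le\kappa(\operatorname{Lie}S)$. Theorem 6.2 gives a nonzero derivation on $\mathrm A_p(S)$. Its pullback along the surjective restriction map is a nonzero derivation on $\mathrm A_p(G)$. ∎

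## 7. Concluding remarks

**The case $p=2$.** By Lemma 6.1 and [Lo, Lemma 1], $\kappa(G)\ge2$ exactly when $G_e$ is nonabelian. So Theorem 6.5 contains the characterization of weakly amenable Fourier algebras in [FR, LLSS, Lo].

**Other local fields.** If $V$ and $H$ are totally disconnected, locally constant data of compact support in (3.1) give functions with finite range. The idempotents therefore span a dense subspace of $\mathrm A_p(V,H)$, and (2.1) forces every derivation to vanish on them. Dual convolution over a non-archimedean local field thus gives a weakly amenable algebra for every $p$. With Corollary 6.4, this settles Q2 for the affine group of every local field.

**Questions.** Every finite value of $\kappa$ computed above is an even integer, but we have proved only rationality in general. Can other values occur? The question recalled in [CG3], whether $\operatorname{WAP}(\widehat G)$ is an algebra, is not addressed here.
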